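# Corner scattering and a sharp diffusion threshold in the square solitary wave billiard

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a solitary wave of small speed $v$ for the two-dimensional saturable nonlinear Schrödinger equation in a Dirichlet square of side $v^{-\beta}$. Simulations have suggested that this billiard is chaotic, although its point-particle counterpart is integrable. We prove that a corner deflects the wave by an angle of order $v^{2\sqrt2-2}$, up to a logarithmic factor, and we compute the scattering function. For $\beta>\sqrt2-1$, exact solutions realize every two-symbol itinerary of length $v^{-K}$, for any $K$. The exponent $\beta=2\sqrt2-2$ is a sharp threshold. Below it, the direction of motion is conserved up to $o(1)$ for times longer than any power of $1/v$. Above it, some solutions pass from any given direction to any other in polynomial time.

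## I. Introduction

Stable solitary waves of the nonlinear Schrödinger (NLS) equation are commonly modelled as particles. In slowly varying potentials this picture is a theorem [2]. Bambusi and Maspero [3] showed that in a weak potential the particle's energy is almost conserved for times longer than any inverse power of the small parameter.

For a point particle in an enclosure, the shape of the table decides between order and chaos [4]. The square is integrable, since the absolute values of both velocity components are conserved. Smoothing the walls can change the dynamics near corners. Turaev and Rom-Kedar [5] described this through a scattering function and constructed hyperbolic and elliptic periodic orbits.

Cuevas-Maraver, Kevrekidis and Zhang [1] brought the two subjects together. From simulations of a saturable NLS equation they concluded that solitary wave billiards are generically chaotic, even in a square. They also measured a negative Goos-Hänchen shift that shrinks the table. Related numerical observations appear in [6].

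The closest rigorous work concerns one dimension, where a wall acts as a mirror soliton [7]. Holmer and Lin [8] treated slowly interacting pairs of cubic solitons. Moutinho [9] proved that one slow opposite-phase collision is elastic to all orders in the speed, with a logarithmic shift. We know of no earlier theorem on corner scattering, chaos or diffusion for a solitary wave billiard.

Here we prove such theorems for the equation of [1] with Dirichlet walls. Near a corner the wave has three images. The two mirror images repel it and give a separable system. The diagonal image attracts it and is $\sqrt2$ times farther away. Its potential is therefore about $(v^2)^{\sqrt2}$, compared with a kinetic energy of order $v^2$. This term produces the chaos conjectured in [1]. It also limits that conclusion, because in smaller squares the direction of motion cannot spread.

Section II gives the setup. Section III states and proves the results, and Section IV discusses their scope.

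## II. Mathematical Setup

### A. The billiard and its solitary wave

On $Q=(0,L)^2$, with $\mathbf r=(x,y)$, consider

$$i\psi_t=-\nabla^2\psi-f(\psi),\qquad f(\psi)=\frac{2|\psi|^2}{1+|\psi|^2}\psi,\qquad \psi|_{\partial Q}=0. \tag{1}$$

Since $f$ is smooth and globally Lipschitz, data in $H^2\cap H^1_0$ give global classical solutions. These conserve mass and energy and depend continuously on the data in $L^2$ [10].

Fix $\omega\in(0,2)$ and put $\kappa=\sqrt\omega$. We use the real inner product $\langle u,w\rangle=\operatorname{Re}\int\bar uw$, its norm $\|\cdot\|$, and $J=-i$. Then $u=e^{-i\omega t}\psi$ solves

$$u_t=J\mathcal E(u),\qquad \mathcal E(u)=(-\nabla^2+\omega)u-f(u).$$

Here $2\mathcal E$ is the gradient of the conserved functional

$$S(u)=\int|\nabla u|^2+(\omega-2)|u|^2+2\log(1+|u|^2).$$

Let $\phi=\phi_\omega$ be the positive, radially decreasing ground state of $\mathcal E(\phi)=0$ on $\mathbb R^2$, obtained in [11] by minimization under one constraint. Put $N=\|\phi\|^2$. We check the usual stability conditions by Sturm arguments in the style of [12].

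**Lemma 1.** *The operator $\mathcal L_+=-\nabla^2+\omega-f'(\phi)$ has one negative eigenvalue, and its kernel is spanned by $\partial_x\phi,\partial_y\phi$. Hence $\phi$ lies on a smooth branch $\phi_\mu$. On this branch $N'(\omega)>0$.*

*Proof.* Put $g_1=4\phi^3/(1+\phi^2)^2$ and $g_2=f(\phi)-\omega\phi$. Then

$$\mathcal L_+\phi=-g_1,\qquad \mathcal L_+(r\phi')=2g_2 .$$

The first identity and the constrained minimization give exactly one negative eigenvalue. The nonradial kernel is as stated, by Perron-Frobenius and $\phi'<0$.

A radial kernel element would change sign exactly once and be orthogonal to $g_1$ and $g_2$. But $4g_2/g_1=(2-\omega)\phi^2+2-2\omega-\omega\phi^{-2}$ is strictly monotone. So some combination of $g_1,g_2$ changes sign at that same point only, a contradiction.

Let $\dot\phi=\partial_\omega\phi$, so that $\mathcal L_+\dot\phi=-\phi$. Let $\zeta$ be the radial solution of $\mathcal L_+\zeta=0$ on $r>0$ that is positive and decaying at infinity. By oscillation theory it has one zero $r_0$, and $\zeta\sim c\log r$ at the origin with $c>0$. Green's formula gives

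$$\langle\zeta,g_2\rangle=0,\qquad \langle\zeta,\phi\rangle=2\pi c\,\dot\phi(0),\qquad \int_{r>r_0}\zeta g_2=-\pi r_0^2\phi'(r_0)\zeta'(r_0)>0 .$$

Since $g_2/\phi$ decreases, its value $\ell$ at $r_0$ is positive, and $\langle\zeta,g_2-\ell\phi\rangle<0$. Thus $\dot\phi(0)>0$.

Each component of $\{\dot\phi>0\}$ supplies a negative direction for $\mathcal L_+$. So this set is a disc $r<r_1\le\infty$. Finally, $\langle\dot\phi,g_1\rangle=\langle\dot\phi,2g_2\rangle=N$ and $g_1-2g_2=2\omega\phi-\phi^2g_1$. Therefore

$$\omega N'=\langle\dot\phi,\phi^2g_1\rangle=\langle\dot\phi,(\phi^2-\phi(r_1)^2)g_1\rangle+\phi(r_1)^2N>0.\qquad\blacksquare$$

### B. Images and scales

For $z=(q,p,\gamma,\mu)$, with center $q$ and velocity $p$, put

$$u_z=e^{i\gamma+ip\cdot(\mathbf r-q)/2}\phi_\mu(\mathbf r-q),\qquad \Phi_z=\sum_g(\det g)\,u_z\circ g .$$

The sum runs over the group generated by reflections in the walls, so $\Phi_z$ vanishes on $\partial Q$. On the plane, $u_z$ is an exact solution when

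$$\dot z=X^0:=(p,\,0,\,\mu-\omega+|p|^2/4,\,0).$$

We launch the wave from the center of $Q$. That is, $\psi(0)=\Phi_z$ with $p=v(\cos\theta_0,\sin\theta_0)$, $\gamma=0$ and $\mu=\omega$. This is the boosted ground state of [1], up to a correction exponentially small in $L$. Throughout, $\beta>0$ is fixed, $v\to0$, and

$$L=v^{-\beta},\qquad\lambda=\log(1/v),\qquad\Lambda=\lambda^2,\qquad\delta=(v^2\sqrt\lambda)^{\sqrt2-1}.$$

The interaction with the images will be described by

$$V(s)=\frac{2a}{\sqrt\pi}K_0(2\kappa s)\sim\frac{a\,e^{-2\kappa s}}{\sqrt{\kappa s}},\qquad a=\frac{\big(\int e^{\kappa x}f(\phi)\,d\mathbf r\big)^2}{2\sqrt\pi\,N},$$

$$W(q)=\sum_{\rm walls}V(d_j)-\sum_{\rm corners}V(r_j).$$

Here $d_j$ and $r_j$ are the distances from $q$ to the four walls and the four corners. Put $d=\min d_j$ and $\rho=e^{-1.998\kappa d}$. We work in the region

$$\mathcal Z=\{\rho<v^{1.99},\ |p|<2v,\ |\mu-\omega|<v\}.$$

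We use four conventions.

- For a vector field $X$ on $\mathcal Z$, $X\Psi$ denotes the derivative of $\Psi_z$ along $X$.
- $\mathcal O(h)$ means a bound $Ch$ that persists under any fixed number of the derivatives $\partial_q,\partial_\gamma,v\partial_p,v\partial_\mu$.
- $\tilde O(h)$ allows an extra power of $\lambda$. For phase-space functions it includes any fixed number of derivatives in the variables in use.
- *Negligible* means $O(v^n)$, where $n$ can be made arbitrarily large by increasing the order $M$ of the construction below.

By Lemma 1 and Weinstein's theorem [13, 2], $\mathcal E'(\phi)$ is $H^1$-coercive on the orthogonal complement of the six vectors $i\partial_ju_z$, taken at the resting wave. Extending by zero and perturbing, we obtain constants $c,C_*>0$ such that

$$\langle\mathcal E'(\Phi_z)\epsilon,\epsilon\rangle+C_*\sum_j\langle\epsilon,i\partial_j\Phi_z\rangle^2\ge c\|\epsilon\|_{H^1}^2\qquad(z\in\mathcal Z,\ \epsilon\in H_0^1(Q)). \tag{2}$$

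## III. Analytical Results

Fix $K\ge2$ and a compact interval of directions $\mathcal I\subset(0,\pi/2)$. All statements hold for sufficiently small $v$.

We show in Section III A that $\psi=e^{i\omega t}\Phi_{z(t)}+O(v^{1.99})$ in $H^1$ for $0\le t\le v^{-K}$. Call the wave *free* when it is farther than about $\Lambda$ from every wall. It *visits a corner* when it is within about $\Lambda$ of two walls. Section III B makes these zones precise. At free times, $\psi$ is within $O(v^K)$ of a boosted ground state of speed $v$, and its *direction* is $\theta=\arctan|p_2/p_1|$.

At a corner, let $t_j$ be the time when $p_j$ changes sign. The *impact parameter* is $b=\kappa v(t_2-t_1)$.

**Theorem 1 (corner scattering).** *Uniformly for bounded $b$ and $\theta\in\mathcal I$, a corner visit changes the direction by $\delta\,[\Gamma(b,\theta)+o(1)]$, where*

$$\Gamma=-\frac{a(\sin\theta\cos\theta)^{\sqrt2-1}}{2^{1/4}(2a)^{\sqrt2}}\;\partial_b\int_{\mathbb R}\operatorname{sech}^{\sqrt2}(s\cos\theta)\,\operatorname{sech}^{\sqrt2}\big((s-b)\sin\theta\big)\,ds .$$

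*The function $\Gamma$ is odd in $b$ and positive for $b>0$.*

A *flight of type* $m=(m_1,m_2)$ joins consecutive corner visits, with $m_1-1$ reflections from vertical walls and $m_2-1$ from horizontal walls in between. We take $m_1,m_2$ positive, odd and coprime. The first flight starts at the center and is the second half of such a flight.

**Theorem 2 (chaos).** *Let $\beta>\sqrt2-1$. For every open subinterval of $\mathcal I$ there are two flight types $m\ne m'$, with directions in that subinterval, that have the following property. Every word in $\{m,m'\}^n$ with $n\le v^{-K}$ is the sequence of the first $n$ flights of the solution of (1), for an interval of launch angles.*

In particular, launch angles within $O(2^{-n})$ of each other can produce different itineraries in $n$ flights.

**Theorem 3 (sharp threshold).**

1. *If $\beta<2\sqrt2-2$, then for every $\theta_0\in\mathcal I$ we have $\theta(t)=\theta_0+o(1)$, uniformly at free times $t\le v^{-K}$.*
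2. *If $\beta>2\sqrt2-2$, then for all $\theta_a,\theta_b\in\mathcal I$ there is a launch angle $\theta_a+o(1)$ for which $\theta(t)=\theta_b+o(1)$ at some time $t\le CL/(v\delta^2)$.*

### A. The dynamical orbit of the solitary wave

We first construct an almost invariant manifold by the standard slow-manifold iteration [14]. The calculation of forces from overlapping tails goes back to [15].

**Lemma 2.** *For every $M$ there are smooth functions $\Psi_z\in H^2\cap H_0^1$ and a vector field $X$ on $\mathcal Z$ such that*

$$D:=J\mathcal E(\Psi)-X\Psi=\mathcal O(v^M)\quad\text{in }L^2,$$

*and $\Psi-\Phi=\mathcal O(\rho)$ in $H^2$ with weight $e^{c|\mathbf r-q|}$. Moreover,*

$$X_q=p+\mathcal O(\rho),\qquad X_p=-\nabla W+\mathcal O(v^{0.99}\rho),\qquad X_\mu=\mathcal O(v^{0.99}\rho). \tag{3}$$

*The construction respects phase rotations, the symmetries of the square, and time reversal.*

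*Proof.* *Overlaps.* Fix $\kappa'\in(0.999\kappa,\kappa)$ and put

$$E=e^{-\kappa'|\mathbf r-q|},\qquad E_*=\sum_{g\ne1}e^{-\kappa'|\mathbf r-gq|}.$$

Up to constants, these bound $u_z$ and $\Phi-u_z$ with all derivatives. We have $EE_*\le C\rho e^{-c|\mathbf r-q|}$ everywhere, and $E_*\le CE$ on $Q$.

Hence the antisymmetric matrix $\langle\partial_l\Phi,i\partial_j\Phi\rangle$ differs from its whole-plane value by $\mathcal O(\rho)$. Up to $\mathcal O(v)$, its nonzero entries are determined by

$$\langle\partial_{p_j}\Phi,i\partial_{q_j}\Phi\rangle=N/4,\qquad\langle\partial_\mu\Phi,i\partial_\gamma\Phi\rangle=-N'/2. \tag{4}$$

Also,

$$\mathcal E(\Phi)=iX^0\Phi-F,\qquad F=f(\Phi)-\sum_g(\det g)f(u_z\circ g). \tag{5}$$

On $Q$, both $F$ and its $z$-derivatives are bounded by $CE^2E_*\le C\rho E$.

*Iteration.* Start from $(\Phi,X^0)$, whose defect is $iF$. Let $\mathcal L=\mathcal E'(\Phi)$. Given a pair $(\Psi,X)$ with defect $D=\mathcal O(h)$, $h\le\rho$, solve

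$$i\mathcal L\varphi+\xi\Phi=D,\qquad\langle\varphi,i\partial_j\Phi\rangle=0, \tag{6}$$

for a function $\varphi$ and a vector $\xi\in\mathbb R^6$.

By (2) and Lax-Milgram, with $\xi$ as Lagrange multiplier, there is a unique solution, and $\|\varphi\|_{H^2}+|\xi|\le C\|D\|$. Conjugation by the weight $\exp\big(c\sqrt{1+|\mathbf r-q|^2}\big)$ perturbs this system by $O(c)$. So the bound also holds in weighted norms for small $c$. Differentiating (6) gives $\varphi,\xi=\mathcal O(h)$.

The defect of $(\Psi+\varphi,X+\xi)$ is

$$J[\mathcal E(\Psi+\varphi)-\mathcal E(\Psi)-\mathcal L\varphi]-\xi(\Psi-\Phi)-(X+\xi)\varphi=\mathcal O\big((v+\rho/v)h\big).$$

Each step thus gains a factor $v^{0.99}$, and finitely many steps suffice. Uniqueness in (6) preserves the symmetries.

*The force.* Only the first $\xi$ matters for (3). By (5), $\mathcal L\partial_j\Phi$ is a combination of the vectors $i\partial_l\Phi$, up to $\mathcal O(v)$. Pairing (6) with $i\partial_j\Phi$ therefore gives

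$$\sum_l\xi_l\langle\partial_l\Phi,i\partial_j\Phi\rangle=\langle F,\partial_j\Phi\rangle+\mathcal O(v\rho). \tag{7}$$

At a cost $\mathcal O(v\rho)$ we may set $p=0$ and $\mu=\omega$ on the right, and by phase invariance $\gamma=0$. Then $F$ and $\Phi$ are real, so $\langle F,\partial_\gamma\Phi\rangle=0$.

Next, $F=f'(u_z)(\Phi-u_z)+O(EE_*^2)$. Extending the integrals to the plane gives

$$\langle F,\partial_q\Phi\rangle=\sum_{g\ne1}(\det g)(\nabla I)(q-gq)+\mathcal O(\rho^2),\qquad I=f(\phi)*\phi .$$

Now $I=\frac1{2\pi}K_0(\kappa|\cdot|)*f(\phi)*f(\phi)$. The addition theorem for $K_0$ and the decay of $f(\phi)$ give

$$I(R)=\tfrac N2V(R/2)+O(e^{-2\kappa R}),$$

with derivatives. The four mirror images have $\det g=-1$ and lie at distances $2d_j$. The four diagonal images have $\det g=1$ and lie at distances $2r_j$. All other images are at distance at least $2L$. Hence

$$\langle F,\partial_q\Phi\rangle=-\tfrac N4\nabla W+\mathcal O(\rho^2)\qquad(p=0,\ \mu=\omega). \tag{8}$$

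Equations (4), (7) and (8) prove (3). $\blacksquare$

A *pseudo-orbit* is a curve $z(t)$, $0\le t\le v^{-K}$, for which $\dot z-X$ is negligible. We require that it start with $d\ge c\Lambda$ and with $|p|-v$ and $\mu-\omega$ negligible.

**Lemma 3.** *A pseudo-orbit cannot leave $\mathcal Z$. Whenever $d\ge c\Lambda$, both $|p|-v$ and $\mu-\omega$ are negligible. Between two such times, $p_2$ changes negligibly if the center stays $c\Lambda$ away from the horizontal walls. The same holds for $p_1$ and the vertical walls.*

*Proof.* The function $\Psi_{z(t)}$ solves the equation up to a negligible $L^2$ error. So its mass and $S(\Psi)$ vary negligibly. The mass is $N(\mu)+O(\rho)$, which gives $\mu-\omega=O(\rho)$ up to a negligible term.

By (5) and (8), $\nabla_qS(\Phi)=\frac N2\nabla W+O(\rho^2)$ at $p=0$, $\mu=\omega$. By (5), the $(p,\mu)$-derivatives of $S(\Phi_z)$ differ from those of the whole-plane value $S(u_z)$ by $O(\rho)$. Also $S(\Psi)-S(\Phi)=O(v\rho)$.

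Integrate first in $q$, along a ray from the center of $Q$, and then in $(p,\mu)$. Up to a negligible term, conservation of $S$ becomes

$$\tfrac12|p|^2+W=\tfrac12v^2+O(v\rho).$$

Since $r_j\ge\sqrt2\,d$, we have $W\ge(1-o(1))V(d)$. It follows that $|p|\le(1+o(1))v$ and $\rho\le v^{1.997}$. This proves the first two assertions.

For the last, consider $\int\zeta(y)\operatorname{Im}\bar\Psi\partial_y\Psi$. Here $\zeta$ vanishes near the horizontal walls and equals one at distance at least one from them. The momentum flux through the vertical walls vanishes, because $\partial_y\Psi=0$ there. The other fluxes are supported where $\zeta'\ne0$, and are negligible by the weighted bound in Lemma 2. When $d\ge c\Lambda$, the integral equals $Np_2/2$ up to a negligible term. $\blacksquare$

A direct energy estimate for the radiation would lose a factor at every reflection. We avoid this with an adiabatic invariant, built by the superadiabatic iteration of [16]. Put

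$$\widehat{\mathcal L}_z=\mathcal E'(\Psi)+C_*\sum_j\langle\cdot,i\partial_j\Psi\rangle\, i\partial_j\Psi=-\nabla^2+\omega+B_z .$$

Here $B=\mathcal O(1)$ is bounded and symmetric on $L^2$, and $\widehat{\mathcal L}$ is coercive by (2).

**Lemma 4.** *There are symmetric operators $G_z=\mathcal O(1)$ on $L^2$, with $G\ge c>0$, such that for $\epsilon\in H^2\cap H_0^1$,*

$$\big|\langle(XG)\epsilon,\epsilon\rangle+2\langle G\epsilon,J\widehat{\mathcal L}\epsilon\rangle\big|\le Cv^M\|\epsilon\|^2 .$$

*Proof.* Let $\mathcal L=-\nabla^2+\omega+B$ be any coercive operator of this form. Then $A=J\mathcal L$ is skew-adjoint and invertible on $H_0^1$ with the inner product $\langle\mathcal L\cdot,\cdot\rangle$. Define $G(B)=\mathcal L|A|^{-1}$, so that $JG=A|A|^{-1}$.

By the spectral theorem, $G$ is symmetric and nonnegative in $L^2$, and

$$GJG=J,\qquad\langle G\epsilon,J\mathcal L\epsilon\rangle=0. \tag{9}$$

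Put $R_s=(\mathcal L+sJ)^{-1}$, and let $R_s^0$ be its value at $B=0$. Coercivity and a Neumann series give $\|R_s\|\le C/(1+|s|)$. The formula $A|A|^{-1}=-\pi^{-1}\,\mathrm{p.v.}\!\int(A-s)^{-1}ds$ yields

$$JG=J+\frac1\pi\int_{\mathbb R}R_sBR_s^0J^{-1}\,ds .$$

So $G$ is bounded on $L^2$ and smooth in $B$, with uniform bounds. By (9) its inverse is bounded, and hence $G\ge c$.

Now define

$$B_0=B,\qquad G_n=G(B_n),\qquad B_{n+1}=B-\tfrac12G_nJ(XG_n).$$

Differentiating $G_nJG_n=J$ shows that $B_{n+1}$ is symmetric. Each application of $X$ gains $v^{0.99}$. By induction, $B_{n+1}-B_n=\mathcal O(v^{0.99(n+1)})$, and coercivity persists. By (9),

$$\langle(XG_n)\epsilon,\epsilon\rangle+2\langle G_n\epsilon,J\widehat{\mathcal L}\epsilon\rangle=2\langle G_n\epsilon,J(B_{n+1}-B_n)\epsilon\rangle .$$

Take $n$ large. $\blacksquare$

**Proposition 5.** *For $0\le t\le v^{-K}$ we have $\psi=e^{i\omega t}(\Psi_{z(t)}+\epsilon)$, where $\|\epsilon\|_{H^1}$ is negligible and $z(t)$ is a pseudo-orbit. It depends continuously on the launch angle.*

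*Proof.* Take $M>3K$. The implicit function theorem and (4) determine $z$ from the conditions $\langle\epsilon,i\partial_j\Psi\rangle=0$. Initially $\epsilon$ is smaller than any power of $v$. Work on a time interval where $z\in\mathcal Z$ and $\|\epsilon\|_{H^1}\le v^K$.

The added term in $\widehat{\mathcal L}$ vanishes on $\epsilon$, so

$$\dot\epsilon=J\widehat{\mathcal L}\epsilon-(\dot z-X)\Psi+D+\mathcal N,\qquad|\mathcal N|\le C|\epsilon|^2 .$$

Differentiate the orthogonality conditions and use

$$\mathcal E'(\Psi)\partial_j\Psi=i(\partial_jX)\Psi+iX\partial_j\Psi+i\partial_jD .$$

The terms linear in $\epsilon$ cancel, apart from those containing $\partial_jD$ or $\dot z-X$. Thus

$$|\dot z-X|\le C(v^M+\|\epsilon\|^2).$$

Let $Z=\langle G\epsilon,\epsilon\rangle^{1/2}$. Lemma 4 and the bound $\|\mathcal N\|\le C\|\epsilon\|\|\epsilon\|_{H^1}$ give $\dot Z\le C(v^M+v^KZ)$. Hence $\|\epsilon\|\le Cv^{M-K}$ and $|\dot z-X|\le Cv^M$.

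It follows that $S(\Psi_z)$ varies by $O(v^{M-K})$. Since

$$S(\Psi+\epsilon)=S(\Psi)+\|\nabla\epsilon\|^2+O(\|\epsilon\|),$$

conservation of $S$ gives $\|\epsilon\|_{H^1}^2\le Cv^{M-K}$. This improves the assumed bound, and Lemma 3 keeps $z$ in $\mathcal Z$. Continuity in the launch angle follows from the $L^2$ continuity of the flow. $\blacksquare$

### B. Goos-Hänchen shifts and scattering by a corner

Without its corner terms, $W$ is separable. Define the action variables $w_j>0$ of the separable system by

$$\tfrac12w_j^2=\tfrac12p_j^2+V(q_j)+V(L-q_j).$$

We consider only $w_j\asymp v$ with $w_1^2+w_2^2<4v^2$. Write the time between turning points of the one-dimensional motion as

$$T(w)=\frac{L-2\sigma(w)}{w}.$$

Thus $\sigma$ is the shrinkage of the table measured in [1].

Let $\bar q$ be the turning point near $0$, so that $V(\bar q)=w^2/2$ up to a negligible term. The ratio $V(\bar q+u)/V(\bar q)$ is at most $e^{-2\kappa u}$ and converges to it. Measure time from the turning point. For $|vt|\le C\Lambda$, quadrature gives

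$$q_j(t)-\bar q\ge\kappa^{-1}\log\cosh(\kappa wt)-o(1), \tag{10}$$

with equality up to $o(1)$ for bounded $vt$. Dominated convergence in the integral for $T$ gives $\sigma=\bar q-\kappa^{-1}\log2+o(1)$. That is,

$$\sigma(w)=\frac1{2\kappa}\log\frac{a}{2w^2\sqrt{\log(1/w)}}+o(1). \tag{11}$$

Let $Y_j$ be $L/T(w_j)$ times the time elapsed on this one-dimensional orbit since a turn at the wall $q_j=0$. We lift $Y_j$ continuously to $\mathbb R$. This unfolds the billiard: the walls become the grid lines $Y_j\in L\mathbb Z$, and the corners become the lattice $L\mathbb Z^2$.

The change of variables $(q_j,p_j/v)\leftrightarrow(Y_j,w_j/v)$ has $\tilde O(1)$ derivatives in both directions. To see this, use the time $s=vt$. By (10), the coefficients $v^{-2}V^{(k)}(q_j(s))$ of the variational equations are $O(e^{-c|s|})$. Gronwall's inequality then gives polynomial growth in $s$ at every order. For $|s|\ge C\Lambda$ the motion is uniform up to negligible terms, until the next wall. The Jacobian is of order one by area preservation. The same bounds give $\sigma=\tilde O(1)$ as a function of $w/v$.

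We now fix the zones. A state is *free* if both $Y_j$ are at distance at least $\Lambda$ from $L\mathbb Z$. It lies in a *corner zone* if neither is, and in a *wall strip* otherwise. By (3), the field $X$ takes the form

$$\frac{dY_j}{ds}=\nu(w_j)+\mathcal R,\qquad\frac{d(w_j/v)}{ds}=\mathcal R,\qquad\frac{d(\mu/v)}{ds}=\mathcal R,\qquad\nu(w)=\frac{L}{vT(w)} . \tag{12}$$

Each remainder $\mathcal R$ is, with its derivatives:

- negligible at free states;
- $\tilde O(v^{0.98})$ in wall strips, since $v^{0.99}\rho/v^2\le v^{0.98}$;
- $\tilde O(\delta)$ in corner zones, since $V(r_j)\le V(\sqrt2d)=\tilde O(v^{2\sqrt2})$.

Crossing a strip takes a time $s=O(\Lambda)$. Lemma 3 and (12) now give the following.

**Proposition 6.** *Between corner visits, the direction at free times is constant up to a negligible error. After $n$ wall reflections, $Y$ lies within $\tilde O((n+1)v^{0.98})$ of a straight line of slope*

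$$\Theta(\theta)=\frac{\nu(v\sin\theta)}{\nu(v\cos\theta)}=\tan\theta+\tilde O(1/L).$$

This justifies the shrunken rectangle proposed in [1], with the explicit shrinkage (11). Flat walls therefore do not change the direction, at any algebraic order in $v$.

*Proof of Theorem 1.* Place the corner at the origin and put $r=|q|$. By (3),

$$\frac d{dt}\frac{w_1^2}2=p_1\,\partial_{q_1}V(r)+O(v^{3.98}).$$

The visit lasts a time $O(\Lambda/v)$, so the last term contributes $\tilde O(v^{2.98})=o(v^2\delta)$. By (12), we may evaluate the first term on the separable orbit, at a cost $\tilde O(v^2\delta^2)$.

The turning points satisfy

$$e^{-2\kappa\bar q_j}\sim\frac{w_j^2\sqrt\lambda}{2a},\qquad\kappa\bar q_j\sim\lambda,\qquad\bar q_1-\bar q_2=O(1).$$

Consequently $\bar r:=(\bar q_1^2+\bar q_2^2)^{1/2}=(\bar q_1+\bar q_2)/\sqrt2+o(1)$, and

$$V(\bar r)\sim2^{-1/4}a(2a)^{-\sqrt2}(\sin\theta\cos\theta)^{\sqrt2}\,v^2\delta .$$

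Put $s=\kappa v(t-t_1)$, $S_1(s)=\operatorname{sech}^{\sqrt2}(s\cos\theta)$ and $S_2(s)=\operatorname{sech}^{\sqrt2}(s\sin\theta)$. For bounded $s$, the equality case of (10) gives $V(r)/V(\bar r)\to S_1(s)S_2(s-b)$.

By convexity, $r-\bar r\ge c\sum_j(q_j-\bar q_j)$. So (10) also supplies an exponentially decaying majorant. Dominated convergence gives

$$\Delta\big(w_1^2/2\big)=V(\bar r)\Big[\int S_1'(s)S_2(s-b)\,ds+o(1)\Big].$$

The speed is restored by Lemma 3. Hence the left side equals $-(1+o(1))v^2\sin\theta\cos\theta\,\Delta\theta$, which gives the stated formula.

Finally, the integral equals $\int_0^\infty S_1'(s)[S_2(s-b)-S_2(s+b)]\,ds$. This is odd in $b$ and negative for $b>0$. $\blacksquare$

### C. Chaotic itineraries and diffusion

We steer the wave by the nested-interval method of symbolic dynamics [17]. Define $\theta(m)$ by $\Theta(\theta(m))=m_2/m_1$, and put $c_1=\min_{\mathcal I}\Gamma(1,\cdot)>0$.

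**Proposition 7.** *Fix $\alpha>0$. Let $m^1,\dots,m^n$, with $n\le v^{-K}$, be flight types such that $\theta(m^j)\in\mathcal I$ and*

$$\frac{v^{-\alpha}}{L\delta}\le|m^j|\le\min(v^\alpha L,\,v^{-0.9}),\qquad|\theta(m^{j+1})-\theta(m^j)|\le\tfrac12c_1\delta . \tag{13}$$

*For an interval of launch angles, these are the first $n$ flights of the solution of (1). The $j$-th flight has direction $\theta(m^j)+o(\delta)$.*

*Proof.* The total time is polynomial in $1/v$, so Proposition 5 applies with a larger $K$. The target lattice points are

$$P_1=(L/2,L/2)+Lm^1/2,\qquad P_j=P_{j-1}+Lm^j .$$

Put $\Delta_j=\lambda^3/(L|m^j|)$, which is $o(\delta)$ by (13). Define $b_j$ from the times at which $Y_1$ and $Y_2$ reach the coordinates of $P_j$. Since $Y_1$ and $Y_2$ increase strictly, $b_j$ is continuous in the launch angle.

Suppose that we have a compact interval of launch angles on which:

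- the first $j-1$ flights are as prescribed;
- the $j$-th flight starts with direction within $\Delta_j$ of $\theta(m^j)$;
- the two extreme directions are attained at the endpoints.

For $j=1$, take the launch angles within $\Delta_1$ of $\theta(m^1)$.

The flight involves $O(|m^j|)$ wall reflections, and $|m^j|v^{0.98}\le v^{0.08}$. By Proposition 6, the orbit stays within $O(\lambda^3)$ of the target segment until it next enters a corner zone. Since $m^j$ is primitive, every lattice point other than the targets is at distance at least $cL/|m^j|\ge cv^{-\alpha}$ from that segment. So no other corner intervenes.

At the two endpoints, the orbit misses $P_j$ on opposite sides, by a distance of order $\lambda^3$. Hence there is a subinterval on which $|b_j|\le1$, with $b_j=-1$ at one end and $b_j=1$ at the other.

By Theorem 1, the outgoing directions at these ends are $\theta(m^j)\pm\delta\,\Gamma(1,\theta(m^j))+o(\delta)$. By (13), they lie on opposite sides of $\theta(m^{j+1})$, at distance at least $c_1\delta/3$. The outgoing direction is continuous in the launch angle. So a further subinterval satisfies the inductive hypothesis for $j+1$. $\blacksquare$

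*Proof of Theorem 2.* Choose a fixed primitive vector $k$, with entries of opposite parity, whose direction lies in the given subinterval. There is an integer vector $l$ with odd entries and $\det(k,l)=1$. Put

$$m=l+2\lceil C\delta^{-1/2}\rceil k,\qquad m'=m+2k .$$

Both vectors are primitive, have odd entries, and have length comparable to $\delta^{-1/2}$. Since $|\det(m,m')|=2$, their directions differ by at most $c_1\delta/2$ when $C$ is large.

If $\beta>\sqrt2-1$, then $L\delta^{1/2}$ exceeds a positive power of $1/v$. Thus (13) holds for every word, with a small fixed $\alpha$. $\blacksquare$

*Proof of Theorem 3, part 2.* Choose a prime $m_1$ between $C/\delta$ and $2C/\delta$. Let $m_2$ run monotonically through the odd integers not divisible by $m_1$, so that $\theta(m)$ moves from $\theta_a+o(1)$ to $\theta_b+o(1)$. Consecutive slopes differ by at most $4/m_1$.

If $\beta>2\sqrt2-2$, then $L\delta$ exceeds a positive power of $1/v$. Also $|m|\asymp\delta^{-1}\ll v^{-0.9}$. Thus (13) holds for large $C$. There are $O(1/\delta)$ flights, each of duration $O(L/(v\delta))$. $\blacksquare$

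### D. Barriers to diffusion in smaller squares

It remains to prove part 1 of Theorem 3. Let $\beta<2\sqrt2-2$, so that $\tau=(L\delta)^{1/3}\le v^c$ for some $c>0$. Fix odd coprime $m_1,m_2$, independent of $v$, and put

$$\chi=m_1Y_2-m_2Y_1,\qquad h=m_1L\Big(m_1\frac{\nu(w_2)}{\nu(w_1)}-m_2\Big),\qquad\eta=h/\tau .$$

We show that a pseudo-orbit cannot cross the layer $1\le\eta\le3$. In this layer the orbit drifts slowly past each row of corners, and the deflections cancel to all orders. This is an averaging effect of the kind studied in [18], and we prove it directly using reversibility.

*Step 1: the return map.* Lattice points have $\chi\in L\mathbb Z$. The symmetries of the square make (12) periodic under $L\mathbb Z^2$, so it suffices to study the row $\chi=0$.

Consider the sections $Y_1\in(\mathbb Z+\frac12)m_1L$, identified by translation through $Lm$. For $|\chi|\le\lambda^3$ their points lie near cell centers and are free. Let $\mathcal P(\chi,\eta)$ be the return map of $X$, started with $|p|=v$ and $\mu=\omega$. By Lemma 3, these two quantities return with negligible changes, which we discard.

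With $Y_1$ as independent variable, (12) gives

$$\frac{d\chi}{dY_1}=\frac h{m_1L}+\mathcal R,\qquad\frac{dh}{dY_1}=L\mathcal R .$$

During one return, $\mathcal R$ is $\tilde O(\delta)$ on a set of length $\tilde O(1)$, and negligible elsewhere. The unperturbed flow is a bounded shear in $(\chi,h)$. Gronwall's inequality, applied to (12) and its variational equations, shows that the return map differs from this shear by $\tilde O(L\delta)$. Thus, for $|\chi|\le\lambda^3$ and $0\le\eta\le4$,

$$\mathcal P(\chi,\eta)=(\chi+\tau\eta,\ \eta)+\tilde O(\tau^2). \tag{14}$$

The same estimate shows that pseudo-orbits follow $\mathcal P$ with negligible error per step. Two further properties hold.

- **(a)** Let $B=C\Lambda$ with $C$ large. If $|\chi|\ge B$, the flight avoids the corner zones. By Proposition 6, $\eta$ then changes negligibly.
- **(b)** Time reversal, followed by a lattice translation, acts on the section as $\iota(\chi,\eta)=(-\chi,\eta)$. So $\mathcal P\iota\mathcal P=\iota$ up to a negligible error.

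*Step 2: one passage.* Put $n=\lceil20B/\tau\rceil$. Consider starting points with $\chi\in[-3B,-B]$ and $\eta\in[1,3]$. Write (14) as $\mathcal P=\mathcal P_0+\mathcal P_1$, where $\mathcal P_0$ is the linear shear. Then

$$\mathcal P^l=\mathcal P_0^l+\sum_{k<l}\mathcal P_0^{\,l-1-k}\,\mathcal P_1\circ\mathcal P^k .$$

For $l\le n$ we have $\|\mathcal P_0^l\|=O(B)$ and $n\tau^2=\tilde O(\tau)$. Induction on $l$, in any fixed $C^j$ norm, gives

$$\mathcal P^l(\chi,\eta)=(\chi+l\tau\eta,\ \eta)+\tilde O(\tau). \tag{15}$$

After $n$ steps the orbit has therefore passed the row and lies in $\chi>B$. Let $H=\eta\circ\mathcal P^n-\eta$ be the net change. Its derivatives of every fixed order are $\tilde O(1)$.

By (a), applied at both ends of the passage, $H\circ\mathcal P-H$ is negligible. Fix $\eta$. Then $H(\cdot,\eta)$ takes the same value, up to negligible errors, at a sequence of points that crosses $[-3B,-B]$ with spacing comparable to $\tau$. Lagrange interpolation at $j$ consecutive points shows that $H(\cdot,\eta)$ is constant up to $\tilde O(\tau^j)$ and negligible terms. Since $j$ is arbitrary, it is constant up to a negligible error.

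To identify the constant, choose $l$ with $l\tau\eta=2B+O(\tau)$. By (15) and the intermediate value theorem, there is $\chi_*=-2B+o(1)$ whose $l$-th iterate has $\chi=0$. That iterate is fixed by $\iota$. By (b),

$$\mathcal P^{2l}(\chi_*,\eta)=(-\chi_*,\eta)$$

up to a negligible error. By (a), $H(\chi_*,\eta)$ is negligible. Hence $H$ is negligible for all the starting points considered.

The derivative bounds in (15) also show that negligible errors made at each step remain negligible over a passage. So the conclusion holds for pseudo-orbits.

*Step 3: conclusion.* Suppose that $\eta$ goes from $1$ to $3$, or from $3$ to $1$, before time $v^{-K}$. Choose a crossing interval on which $1\le\eta\le3$. It consists of:

- stretches without corner visits, over which $\eta$ changes negligibly between free times;
- polynomially many complete passages, each with negligible net change;
- at most two incomplete passages or wall crossings, each changing $\eta$ by $o(1)$, by (12) and (15).

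The total change is $o(1)$, a contradiction.

Each layer lies within $o(1)$ of the direction $\arctan(m_2/m_1)$. Ratios of odd coprime integers are dense in $(0,\infty)$. Given $\varepsilon>0$, choose finitely many whose directions are $\varepsilon$-dense in a compact neighborhood of $\mathcal I$. For small $v$, every launch angle in $\mathcal I$ lies between two such barriers at distance $O(\varepsilon)$. By Proposition 5, the direction of the solution remains between them until time $v^{-K}$. $\blacksquare$

## IV. Conclusions and Future Challenges

The chaos suggested in [1] is present in the wave equation itself, and at low speed it is generated by the corners. Flat walls only shrink the table. The diagonal image deflects the wave by an angle of order $\delta$, and this gives three regimes on every time scale $v^{-K}$.

| Side $L=v^{-\beta}$ | Direction of motion | Arbitrary two-symbol itineraries |
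|---|---|---|
| $\beta\le\sqrt2-1$ | conserved up to $o(1)$ | not decided here |
| $\sqrt2-1<\beta<2\sqrt2-2$ | conserved up to $o(1)$ | yes |
| $\beta>2\sqrt2-2$ | can change by order one | yes |

The exponents are the same for all $\omega\in(0,2)$.

Our results are asymptotic in $v$, concern Dirichlet walls, and cover arbitrarily long polynomial times. They do not address infinite times, over which radiation may accumulate. Nor do they estimate the measure of the chaotic launch angles. We have proved that the diffusion threshold $2\sqrt2-2$ is sharp, but we make no such claim for $\sqrt2-1$. Natural next problems are the critical size $L\asymp\delta^{-1}$, walls of finite height, and corners of other angles.
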